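\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}
\title{Counting the Small Edge Cuts of a Fully Dynamic Graph\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains, for every fixed $r$, the number of minimal $r$-edge cuts of an undirected graph under edge insertions and deletions, in polylogarithmic amortized time. This is one case of a general theorem: for all fixed $k$ and $r$, we can count the $r$-tuples of vertices and edges according to the ways in which fewer than $k$ edges can separate them. Within the same bound we can name the $k$-edge-connected component of a vertex, report its size, and list its members. The algorithm keeps a hierarchy of contractions, and it describes every contracted set by a generating function whose logarithm is sparse and changes little under an update.
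\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges, where parallel edges are allowed. For $Y\subseteq V$, we write $\delta(Y)$ for the set of edges with exactly one end in $Y$. A set of $r$ edges is an \emph{$r$-cut} if its removal increases the number of connected components, and it is \emph{minimal} if no proper subset has this effect. Two vertices are \emph{$k$-edge-connected} if no set of fewer than $k$ edges separates them. The classes of this equivalence relation are the \emph{$k$-edge-connected components} of $G$.

For a static graph, linear-time algorithms for these components are classical when $k\le3$. Georgiadis, Italiano and Kosinas~\cite{GIK}, and independently Nadara et al.~\cite{NRSS}, reached $k=4$. The former also count the minimal $3$-cuts in linear time, although there can be $\Theta(n^3)$ of them. Kosinas~\cite{Kos} computed the components in linear time for $k=5$, and Korhonen~\cite{Kor} did so for every fixed $k$.

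Much less is known when the graph changes. Dinitz and Westbrook~\cite{DW} maintain the $4$-edge-connected components under insertions. Under both insertions and deletions, polylogarithmic bounds have been published for $k\le2$. They are amortized in~\cite{HLT}, extend to the sizes of the components in~\cite{HRT}, and are worst-case and randomized in~\cite{MPY}. For $k=3$ the bound was long $O(n^{2/3})$~\cite{GI,EGIN}. Jin and Sun~\cite{JS} test whether two given vertices are $k$-edge-connected with $n^{o(1)}$ worst-case time per operation, for every fixed $k$. The value of the global minimum cut has been studied separately; see~\cite{JST,KK}. These results for higher connectivity concern one cut at a time. We know of no subpolynomial update time for counting the minimal $r$-cuts when $r\ge3$, or for reporting the size of a $k$-edge-connected component when $k\ge3$.

\paragraph*{Our results and techniques}
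We show that all the small cuts of a fully dynamic graph can be accounted for at once. Let $G'$ be the graph obtained by replacing every edge of $G$ with a path of length three. An \emph{element} is a vertex or an edge of $G$, and it has two \emph{points} in $G'$. The points of an edge are the two interior vertices of its path, in a fixed order, and both points of a vertex are the vertex itself. The points of a tuple $a=(a_1,\dots,a_r)$ of elements are indexed by $[r]\times[2]$. A set $Y\subseteq V(G')$ \emph{agrees} with $I\subseteq[r]\times[2]$ if a point lies in $Y$ exactly when its index lies in $I$. The \emph{$k$-pattern} of $a$ is the function
\[
\pi_a(I)=\min\bigl\{k,\ \min\{|\delta(Y)| : Y \text{ agrees with } I\}\bigr\},
\]
where the minimum of the empty set is $\infty$. The number of patterns depends only on $k$ and $r$.

From now on $m$ is an upper bound on the number of edges at any time, and $N=n+m$. We say that operations take \emph{polylogarithmic amortized time} if preprocessing and any $u$ operations take $(N+u)\polylog N$ time in total.

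\begin{theorem}\label{thm:main}
Fix $k,r\ge1$, and let every element $x$ have integer weights $w_1(x),\dots,w_r(x)$ of $O(\log N)$ bits. There is a deterministic algorithm that supports edge insertions, edge deletions and weight changes in polylogarithmic amortized time, and maintains, for every $k$-pattern $\pi$, the value
\[
\sum_{a\,:\,\pi_a=\pi}\ \prod_{i=1}^r w_i(a_i).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For fixed $k$ and $r$, the following can be maintained deterministically in polylogarithmic amortized time per edge insertion or deletion:
(a) the number of minimal $r$-cuts;
(b) for every $i$, the number of sets of $r$ edges whose removal creates exactly $i$ additional components;
(c) the number of pairs of $k$-edge-connected vertices.
Within the same bound we can report (d) the number of sets of $r$ edges that separate two query vertices.
\end{corollary}

\begin{theorem}\label{thm:comp}
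Fix $k$. There is a deterministic algorithm that supports edge insertions and deletions, and returns the size and the least vertex of the $k$-edge-connected component of a query vertex, all in polylogarithmic amortized time. It lists the component in polylogarithmic additional time per vertex.
\end{theorem}

Our bounds are amortized, whereas that of~\cite{JS} is worst-case, and the exponent of the logarithm depends on $k$ and $r$. The restriction to edge cuts matters. If we subdivide the edges of a simple graph and join its original vertices to a $5$-clique, then two original vertices form a separator exactly when they were adjacent. A version of Theorem~\ref{thm:main} for vertex separators would therefore count triangles, which needs polynomial time per operation under the OMv conjecture~\cite{HKNS}.

The proof has two parts. The first is a hierarchy of graphs, each obtained from the previous one by contracting \emph{linked} sets. Such contractions preserve the values of small minimum cuts, as shown by Chalermsook et al.~\cite{CDK}, from whom we also take the idea of charging splits to the boundary of a set. In earlier hierarchies~\cite{JS,GRST}, one update on a level causes several on the next, and this leads to $n^{o(1)}$ time. We only refine each partition between two rebuilds, as in~\cite{HKPW}, and we bound the number of edges that \emph{ever} reach the next level. Periodic rebuilding in the manner of~\cite{HK} then allows logarithmically many levels. We avoid expander decompositions by certifying the absence of balanced small cuts directly. The certificate consists of a core and a flow into it, as in~\cite{SW,BPS}, and the flow is kept by local balancing in the spirit of~\cite{AL}.

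The second part deals with counting. Contraction does not preserve the number of cuts, and it hides the elements that we want to count. So we attach to every contracted set a formal sum that records how the tuples inside it interact with its boundary. This sum is too large to store, but its logarithm is sparse. Taking logarithms is the classical cluster expansion, which has been used for graphs of bounded degree~\cite{PR}; see~\cite{BKS} for dynamic counting in such graphs. Here the degrees are unbounded, and sparsity comes from a bound on important cuts. Moreover, the logarithm is defined in terms of $G$ itself, so the number of coefficients that an update changes does not grow from one level to the next.

\section{Concepts defined on a set of vertices}

Throughout, $k$ and $r$ are fixed. Constants in $O(\cdot)$ and exponents in $\polylog$ may depend on them. Dictionaries are balanced search trees.

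Let $X$ be a set of vertices of a graph, and let $\partial X=\delta(X)$ be its \emph{boundary}. For $A\subseteq X$, let $d(A)$ be the number of edges between $A$ and $X\setminus A$, let $T(A)$ be the set of boundary edges incident with $A$, and let $t(A)=|T(A)|$. The set $X$ will be clear from the context. The \emph{volume} $\vol(A)$ is the sum of the degrees in $A$. We call $A$ \emph{overloaded} if $d(A)<k$ and $d(A)<t(A)$, and \emph{violating} if both $A$ and $X\setminus A$ are overloaded. The set $X$ is \emph{linked} if it has no violating subset.

\subsection{Tables}

In the rest of this section we work in $G'$. A \emph{partial tuple} $a$ in $X$ has a set $J\subseteq[r]$ of \emph{labels} and assigns to every $i\in J$ an element $a_i$ whose points lie in $X$. Its weight is $w(a)=\prod_{i\in J}w_i(a_i)$. For $I\subseteq J\times[2]$ and $B\subseteq\partial X$, we define
\[
\kappa_{X,a}(I,B)=\min\Bigl\{k,\ \min\{\,d(Y)+|T(Y)\mathbin{\triangle}B| : Y\subseteq X \text{ agrees with } I\,\}\Bigr\}.
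\]
Thus $B$ prescribes the sides of the outer ends of the boundary edges. For $X=V(G')$ we get the pattern of $a$. We write $\bar I$ and $\bar B$ for complements, and we put $\beta_X(B)=\min\{|B|,|\bar B|\}$ and $e_X(B)=\min\{k,\beta_X(B)\}$.

\begin{lemma}\label{lem:identity}
$X$ is linked if and only if $\kappa_{X,a}=e_X$ for the empty tuple $a$.
\end{lemma}
\begin{proof}
The choices $Y=\emptyset$ and $Y=X$ give $\kappa_{X,a}\le e_X$. Let $X$ be linked and $d(Y)<k$. After complementing $Y$ and $B$ if necessary, we have $t(Y)\le d(Y)$, and so $d(Y)+|T(Y)\mathbin\triangle B|\ge|B|$. This gives equality. Conversely, if $Y$ is violating, then $B=T(Y)$ has value at most $d(Y)<e_X(B)$.
\end{proof}

Let $X$ be linked. A \emph{table} with labels $J\ne\emptyset$ is a function $\kappa(I,B)$ with values in $\{e_X(B),\dots,k\}$ that satisfies $\kappa(\bar I,\bar B)=\kappa(I,B)$. The only table without labels is $e_X$. By Lemma~\ref{lem:identity}, every $\kappa_{X,a}$ is a table. The \emph{product} of two tables with disjoint labels is
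\[
(\kappa\kappa')(I\cup I',B)=\min\{k,\ \kappa(I,B)+\kappa'(I',B)-e_X(B)\}.
\]
In words, we add the excesses over $e_X$ and truncate. We declare the product to be the zero element when the labels intersect. Formal rational combinations of tables then form a commutative algebra with identity $e_X$. A product of more than $r$ labeled tables vanishes, so $\exp$ and $\log$ are given by finite series. Our main objects are
\[
P_X=\sum_a w(a)\,\kappa_{X,a}\qquad\text{and}\qquad C_X=\log P_X,
\]
where the sum is formal and ranges over all partial tuples in $X$, including the empty one.

Suppose that $X$ is partitioned into linked sets $x$, none of which separates the two points of an element. Let $E_X$ be the union of their boundaries. Given tables $\kappa_x$ with pairwise disjoint labels, their \emph{composition} is
\begin{equation}\label{eq:comp}
(I,B)\ \mapsto\ \min\Bigl\{k,\ \min_{L\subseteq E_X,\ L\cap\partial X=B}\ \sum_x\kappa_x(I_x,L\cap\partial x)\Bigr\},
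\end{equation}
where $I_x$ is the part of $I$ that belongs to the labels of $\kappa_x$.

\begin{lemma}\label{lem:comp}
$\kappa_{X,a}$ is the composition of the tables $\kappa_{x,a_x}$, where $a_x$ is the part of $a$ in $x$. Also, $X$ is linked if and only if it is linked after every $x$ is contracted to a vertex.
\end{lemma}
\begin{proof}
Given $Y$ and $B$, let $L$ consist of $B$ and of those edges of $E_X\setminus\partial X$ that have a fixed, arbitrarily chosen end in $Y$. The costs of the sets $Y\cap x$ then add up to the cost of $Y$. Conversely, given $L$, let $Y$ be the union of optimal sets for the various $x$. Every edge of $E_X$ that is counted in the cost of $Y$ disagrees with $L$ at one of its ends, and is counted there. This proves the first claim. For the empty tuple, the tables $e_x$ are the same before and after the contraction, so Lemma~\ref{lem:identity} gives the second claim.
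\end{proof}

\subsection{The logarithm is sparse and stable}

We need the usual relation between moments and cumulants. Suppose we have a collection of \emph{atoms}, each with a coefficient and a non-empty set of labels, and a symmetric relation \emph{near} on them. A \emph{family} $F$ is a set of atoms with pairwise disjoint labels, and $c(F)$ is the product of their coefficients. A family is \emph{connected} if it is non-empty and connected under the relation near. Let $\Lambda(F)$ be a table whose labels are those of $F$, and define
\[
\Lambda^T(F)=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{F'\in\Pi}\Lambda(F'),
\]
where $\Pi$ ranges over the partitions of $F$.

\begin{lemma}\label{lem:cluster}
Suppose that $\Lambda(F_1\cup F_2)=\Lambda(F_1)\Lambda(F_2)$ whenever no atom of $F_1$ is near an atom of $F_2$. Then
\[
\log\sum_F c(F)\Lambda(F)=\sum_{F\text{ connected}}c(F)\Lambda^T(F).
\]
\end{lemma}
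\begin{proof}
By M\"obius inversion, $\Lambda^T$ is the unique function with $\Lambda(F)=\sum_\Pi\prod_{F'\in\Pi}\Lambda^T(F')$ for all $F$. Since products with intersecting labels vanish, this says that $\sum_Fc(F)\Lambda(F)=\exp\sum_{F\neq\emptyset}c(F)\Lambda^T(F)$. Now let $F=F_1\cup F_2$ be disconnected, with nothing near between $F_1$ and $F_2$. By induction, only partitions into connected blocks contribute to $\Lambda(F)-\Lambda^T(F)$. These are the pairs of such partitions of $F_1$ and $F_2$, so they contribute $\Lambda(F_1)\Lambda(F_2)=\Lambda(F)$. Hence $\Lambda^T(F)=0$.
\end{proof}

An \emph{oriented table} is a function $\kappa(I,B)$ that is defined only for $|B|<k$ and has values in $\{|B|,\dots,k\}$. Oriented tables are multiplied as above, with $|B|$ in place of $e_X(B)$, and Lemma~\ref{lem:cluster} applies to them too. A set $S\subseteq\partial X$ is a \emph{support} of $\kappa$ if
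\[
\kappa(I,B)=\min\{k,\ \kappa(I,B\cap S)+|B\setminus S|\}\qquad\text{for all } I \text{ and all } |B|<k.
\]
Supersets and intersections of supports are supports, so there is a least support. The union of supports of two factors is a support of their product. We store an oriented table as its least support together with its values on the subsets of that support. This form does not mention $X$, so tables of different sets can be compared.

We call a linked set $X$ \emph{wide} if $|\partial X|\ge3k$, and \emph{narrow} otherwise. A narrow set has only $O(1)$ tables. The tables of a wide set are determined by their values for $|B|<k$, and we identify them with oriented tables.

Two vertices of $X$ are \emph{$c$-close} if they lie in a connected set $Y\subseteq X$ with $|\delta(Y)|\le c$. A boundary edge is $c$-close to a vertex if its end in $X$ is. By taking unions, if $u$ is $c$-close to $v$ and $v$ is $c'$-close to $w$, then $u$ is $(c+c')$-close to $w$. We use the bound on important cuts (\cite{Marx}; see \cite[Chapter~8]{book}).

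\begin{fact}\label{fact:imp}
For vertices $v\ne z$ of a graph, there are at most $4^c$ sets $Y^*$, each with $z\notin Y^*$ and $|\delta(Y^*)|\le c$, such that every connected set $Y$ with $v\in Y$, $z\notin Y$ and $|\delta(Y)|\le c$ is contained in one of them.
\end{fact}

By contracting the complement of $X$ to a vertex $z$, we see that at most $c4^c$ boundary edges are $c$-close to any given vertex.

\begin{lemma}\label{lem:sparse}
Let $X$ be wide. Every table with a non-zero coefficient in $C_X$ has a support of size $O(1)$, and every boundary edge lies in the least support of $O(1)$ such tables. Consequently, $C_X$ has $O(1+|\partial X|)$ terms for every linked set $X$.
\end{lemma}
\begin{proof}
Let $|B|<k$. The cost of a set $Y$ equals $|B|$ plus the sum of $|\delta(Y')|-2|T(Y')\cap B|$ over the connected components $Y'$ of $Y$. Suppose that this cost is below $k$. Then $d(Y)<k$ and $t(Y)\le2k-2$, so $t(X\setminus Y')>k$ for every component $Y'$. Since $X$ is linked, we get $t(Y')\le d(Y')$. Therefore $|\delta(Y')|<2k$, and the term of $Y'$ is non-negative, so we may discard $Y'$ if it contains no point. Thus
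\begin{equation}\label{eq:wide}
\kappa_{X,a}(I,B)=\min\Bigl\{k,\ |B|+\min_Y\sum_{Y'}\bigl(|\delta(Y')|-2|T(Y')\cap B|\bigr)\Bigr\},
\end{equation}
where $Y$ agrees with $I$, and each of its components $Y'$ contains a point and has $|\delta(Y')|<2k$. The inner minimum is non-negative, because $\kappa_{X,a}\ge e_X$. The boundary edges that are $2k$-close to a point form a support.

Take as atoms the pairs $(i,x)$, where $x$ is an element in $X$, with label $i$ and coefficient $w_i(x)$. The families are then the partial tuples. Call two atoms near if they have points that are $4k$-close. Suppose a tuple consists of two groups with nothing near between them. Then the sets allowed in~\eqref{eq:wide} for the two groups are disjoint and non-adjacent, and their unions are exactly the sets allowed for the whole tuple. So the inner minima add, and Lemma~\ref{lem:cluster} gives
\begin{equation}\label{eq:canon}
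C_X=\sum_{a\text{ connected}}w(a)\,\Lambda^T(a),\qquad\text{where }\Lambda(a)=\kappa_{X,a}.
\end{equation}
The two points of an edge are $2$-close. Hence, for a connected tuple $a$, every edge in the least support of a table of $\Lambda^T(a)$ is $O(1)$-close to every point of $a$. In particular, these edges are $O(1)$-close to each other. By Fact~\ref{fact:imp}, a given edge lies in only $O(1)$ possible supports, each of size $O(1)$. There are $O(1)$ tables with any such support, and $O(1)$ tables with empty support.
\end{proof}

\begin{lemma}\label{lem:stable}
Suppose that one edge of $G'$ is inserted or deleted, or that the weights of one element change. Let $X_1$ be linked before this update, and let $X_2\subseteq X_1$ be linked after it. Let $U=X_1\setminus X_2$, and let $s=|\delta(U)|$ before the update. Then the old $C_{X_1}$ and the new $C_{X_2}$ differ in $O(1+s)$ coefficients.
\end{lemma}
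\begin{proof}
The sizes of the two boundaries differ by at most $s+1$. So if one of the sets is narrow, the claim follows from Lemma~\ref{lem:sparse}. Let both be wide. Let $D$ be the set of vertices of $X_2$ that have an edge to $U$, or are an end of the updated edge, or are a point of the updated element. Then $|D|\le s+2$.

Call a tuple \emph{quiet} if its points lie in $X_2\setminus D$ and none of them is $4k$-close to $D$, either before or after the update. A connected subset of $X_1$ that meets both $X_2$ and $U$ also meets $D$. Hence the connected sets $Y$ with $|\delta(Y)|\le4k$ that contain a point of a quiet tuple are the same before and after, and they have the same $\delta(Y)$ and $T(Y)$. So a quiet tuple contributes the same to~\eqref{eq:canon} at both times.

Consider a connected tuple that is not quiet, and an edge in the least support of one of its tables. This edge is $O(1)$-close to a vertex of $U\cup D$. Thus it is either incident with $U$ or $O(1)$-close to $D$. By Fact~\ref{fact:imp} there are $O(1+s)$ such edges in total. By Lemma~\ref{lem:sparse}, each lies in the least support of $O(1)$ tables of $C_{X_1}$ and $C_{X_2}$. Only these tables, and the $O(1)$ tables with empty support, can have different coefficients.
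\end{proof}

\section{Maintaining a hierarchy of linked sets}

\subsection{Finding a balanced small cut}

In this subsection graphs may have loops. A \emph{pin} is an end of an edge, and a loop has a single pin. The volume of a set of vertices is its number of pins. We write $\mu$ for the current total volume, and we are given a bound $\mu_{\max}\ge\max\{\mu,2\}$ and a parameter $0<\phi<1$. A set $A$ is \emph{sparse} if $0<\vol(A)\le\mu/2$ and $|\delta(A)|\le\phi\vol(A)$. The graph is \emph{$q$-unbreakable} if every $A$ with $|\delta(A)|<k$ has $\vol(A)\le q$ or $\mu-\vol(A)\le q$.

\begin{lemma}\label{lem:balance}
Let $R\ge1$ and $\varepsilon=1/\lceil6R/\phi\rceil$. Starting from the empty graph, we can support edge insertions, edge deletions, the marking and unmarking of pins, and the following request, in amortized time polynomial in $R/\phi$ and $\log\mu_{\max}$. A request may be made when at least $\mu/R$ pins are marked. It either returns a sparse set $A$, in $O(R\vol(A))$ additional time, or certifies that $\vol(A)\le2|\delta(A)|/\varepsilon$ for every set $A$ without marked pins.
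\end{lemma}
\begin{proof}
Put $\tau=2\lceil\log_{1+\varepsilon}\mu_{\max}\rceil+2$ and $\gamma=2\tau/\varepsilon$. An unmarked pin has \emph{supply} $2\tau$, and a marked pin has supply $-12R\tau$. Every non-loop edge carries an integer flow of at most $\gamma$ in one direction. Every pin has an integer \emph{load}, and at every vertex the total load equals the total supply plus the net inflow. A \emph{move} shifts one unit from a pin to a pin whose load is smaller by at least $2$. The two pins must belong to the same vertex, or to the same edge. In the latter case the unit is sent along the edge, provided that the capacity permits. After every update we make moves until none is possible. With heaps at the vertices, each move takes $O(\log\mu_{\max})$ time.

When no move is possible, the loads at a vertex differ by at most $1$, so all loads are $O(R\tau+\gamma)$ in absolute value. A new pin starts with load equal to its supply, and a change of supply changes the load by the same amount. To delete an edge, we cancel its flow and hand the difference between load and supply of each of its pins to another pin of the same vertex. (If there is no other pin, this difference is zero.) Thus an update raises the sum of the squared loads by $O((R\tau+\gamma)^2)$, and every move lowers this sum. This gives the time bound.

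Let $S_i$ be the set of vertices whose least load is at least $i$. We keep the vertices in buckets by least load, together with the volume of each bucket. If $S_\tau$ is empty, then all loads are at most $\tau$. A set $A$ without marked pins then satisfies $\tau\vol(A)\ge2\tau\vol(A)-\gamma|\delta(A)|$, which is the required certificate.

Otherwise, by the choice of $\tau$, some $i\in\{0,2,\dots,\tau-2\}$ has $\vol(S_i)\le(1+\varepsilon)\vol(S_{i+2})$. Write $S=S_i$, and let $z$ be the number of marked pins in $S$. Every edge from $S_{i+2}$ to the complement of $S$ carries $\gamma$ units outwards, and at most $\varepsilon\vol(S)$ other edges leave $S$. Since the total load of $S$ is non-negative,
\[
0\le2\tau\vol(S)-12R\tau z-\gamma|\delta(S)|+2\gamma\varepsilon\vol(S)=6\tau\vol(S)-12R\tau z-\gamma|\delta(S)|.
\]
Hence $|\delta(S)|\le3\varepsilon\vol(S)$ and $z\le\mu/(2R)$. So the complement of $S$ has at least $\mu/(2R)$ pins. The side of smaller volume has volume at least $\vol(S)/(2R)$, and is therefore sparse.
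\end{proof}

We use three standard deterministic tools. A shortest-path forest of depth $h$ from a fixed set of sources can be maintained under edge deletions in total time $O(h)$ per edge~\cite{ES}. A spanning forest of a fully dynamic graph can be maintained in polylogarithmic amortized time~\cite{HLT}. In a dynamic forest we can find, in logarithmic time, the total weight of a tree, a marked vertex of a tree, and the $i$-th vertex of a path~\cite{top}.

\begin{proposition}\label{prop:guard}
There is a number $q\ge1/\phi$, polynomial in $1/\phi$ and $\log\mu_{\max}$, with the following property. Starting from the empty graph, we can support edge insertions, edge deletions and requests, in amortized time polynomial in $1/\phi$ and $\log\mu_{\max}$. A request either certifies that the graph is $q$-unbreakable or returns a sparse set $A$. In the second case, all edges incident with $A$ must be deleted before the next request.
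\end{proposition}
\begin{proof}
Put $\eta=\phi/48$, $h=\lceil\log_{1+\eta}\mu_{\max}\rceil$, $c=\lceil96(2h+1)/\phi\rceil$ and $b=2kc+2$. We use Lemma~\ref{lem:balance} with $R=9b$, and we set $q=2k/\varepsilon>b$. A request with $\mu<b$ is answered at once. Any other request starts a \emph{phase} if none is running. A phase that starts at volume $\mu_0$ ends as soon as more than $\mu_0/(16b)$ updates have been made. Thus we can afford a total time per phase of $\mu_0$ times a polynomial in $1/\phi$ and $\log\mu_{\max}$.

\emph{The structures of a phase.} We divide the initial pins evenly among $b$ colors, so that every color has at least $\mu_0/(2b)$ pins. An edge is \emph{free} if it has been present since the start of the phase and has been used by fewer than $c$ of the paths created below. The free edges form a graph $\Phi$ that only loses edges. For each color $i$, let $V_i$ be the set of vertices that initially hold a pin of color $i$. We maintain the following.
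\begin{itemize}
\item A shortest-path forest of depth $h$ in $\Phi$ with sources $V_i$, and a spanning forest of the subgraph $\Phi_i$ of $\Phi$ induced by the vertices that it reaches. A component of $\Phi_i$ is \emph{major} if its vertices initially held more than half of the pins of color $i$.
\item A set $Z_i$ of existing pins, initially all pins of color $i$, and a copy of the structure of Lemma~\ref{lem:balance} for the current graph with $Z_i$ marked.
\item A forest $F_i$ on $V_i$, initially without edges. Each of its edges stands for a path of the graph, and is removed when an edge of this path is deleted.
\end{itemize}

On a request we do the following for each color $i$, as long as $Z_i$ has pins at vertices $x$ and $y$ that lie in different trees of $F_i$. If one of $x,y$ is not in a major component, we remove its pin from $Z_i$. Otherwise, both lie in the unique major component. We then use binary search on the path from $x$ to $y$ in the spanning forest of $\Phi_i$. This finds adjacent vertices $v,v'$ such that the source of $v$ lies in the tree of $x$ in $F_i$ and the source of $v'$ does not. The two sources are joined through the edge $(v,v')$ by a path of at most $2h+1$ free edges, which we add to $F_i$ as a new edge.

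A deletion destroys at most $c$ paths, so at most $\mu_0+c\mu_0/(16b)\le2\mu_0$ paths are created in a phase. This bounds the running time. It also shows that at most $2\mu_0(2h+1)/c\le\phi\mu_0/48$ edges cease to be free through use.

Call color $i$ \emph{alive} if $|Z_i|\ge\mu_0/(8b)$. This implies $|Z_i|\ge\mu/R$. If $\Phi_i$ has a major component, then $i$ is alive. Indeed, this component has always been part of a major component, so its more than $\mu_0/(4b)$ initial pins of color $i$ have left $Z_i$ only through deletions.

\emph{At least $b/2$ colors are alive.} We make a request to the structure of Lemma~\ref{lem:balance} for each of them, stopping if we obtain a sparse set, which we return. Suppose that we obtain none, and consider a cut with fewer than $k$ edges. It meets fewer than $kc<b/2$ paths, so some alive color $i$ has no path that meets it. Then $Z_i$ lies on one side, and the other side has volume at most $2k/\varepsilon=q$.

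\emph{Fewer than $b/2$ colors are alive.} We give every vertex its initial degree as its weight, and we partition $\Phi$ by growing balls. We take any remaining vertex of positive weight, and remove the smallest ball around it whose weight grows by a factor of at most $1+\eta$ when the radius grows by one. Every ball has radius at most $h$, and at most $\eta\mu_0$ free edges join different balls. Any two vertices of $V_i$ in one ball are connected in $\Phi_i$.

No ball has weight above $7\mu_0/8$. Otherwise, fewer than $b/2$ colors would have half of their pins or more outside that ball, and all other colors would be alive. So we can group the balls into two sides, each of weight at least $\mu_0/8$, and assign new vertices arbitrarily. Both sides have current volume at least $\mu_0/16$. The number of edges between them is at most $\eta\mu_0+\phi\mu_0/48+\mu_0/(16b)\le\phi\mu_0/16$. We return the side of smaller volume. The deletion of its edges ends the phase, so this case occurs at most once per phase.
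\end{proof}

\subsection{One level}

We consider a loopless graph $H$ that undergoes three kinds of \emph{changes}: edge insertions, edge deletions, and \emph{vertex splits}. A vertex split creates a vertex $x'$ from a vertex $x$, moves some edges from $x$ to $x'$, and creates some edges between $x$ and $x'$. Its \emph{size} is one plus the number of edges moved or created, and the other changes have size one. The \emph{mass} of a sequence of changes is the number of edges that are ever present, including the initial ones.

Given a bound $M\ge2$ on the mass, we put $\mu_{\max}=2M$ and $\phi=c_0/\log M$, for a sufficiently small constant $c_0>0$. We take $q$ from Proposition~\ref{prop:guard}, and put $Q=8(k+r+1)(q+k)$. A set of vertices is \emph{large} if its volume exceeds $Q$, and \emph{small} otherwise. It is \emph{unbreakable} if its induced subgraph, with a loop in place of each boundary edge, is $q$-unbreakable.

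\begin{proposition}\label{prop:level}
Let $H$ undergo a sequence of changes with mass at most $M$, total size $s$, and at most $u$ insertions. In total time $(M+s)\polylog M$ we can maintain a partition of $V(H)$, whose parts are only ever split, such that after every change:
\begin{enumerate}
\item every part is linked;
\item every large part is unbreakable and has no overloaded subset of volume at most $q$.
\end{enumerate}
The graph obtained by contracting the parts undergoes a sequence of changes with mass at most $M/4+O(u)$, total size $O(M\log M)$, and at most $u$ insertions.
\end{proposition}
\begin{proof}
We start with a single part. The two halves of a split vertex stay in its part. When a part is split, the side of larger volume keeps its name and all its isolated vertices, and the other side $A$ becomes a new part. Membership in the initial part is the default, so isolated vertices need not be visited. In the contracted graph this is a vertex split of size at most $1+\vol(A)$. An insertion or deletion is passed on if its ends lie in different parts.

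Every part has a copy of the structure of Proposition~\ref{prop:guard} for its induced subgraph with loops. A change of $H$ causes a number of updates to these structures that is proportional to its size, and splitting off $A$ causes $O(\vol(A))$ updates. A vertex becomes \emph{dirty} when one of its edges is inserted, deleted, moved, created, or cut by the split of a part. All non-isolated vertices of a new part, including the initial one, are dirty. We treat every part $X$ that has been modified as follows, and after a split we treat both sides again.
\begin{enumerate}
\item[(a)] If $X$ is small, we split it along a violating set, if there is one.
\item[(b)] If $X$ is large, we make a request to its structure. If a sparse set is returned, we split it off.
\item[(c)] If $X$ is large and has been certified, we process its dirty vertices $x$. If $x$ lies in a connected overloaded set of volume at most $q$, we split off this set. Otherwise $x$ ceases to be dirty.
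\end{enumerate}
For (a), we try every set $S$ of fewer than $k$ edges inside $X$. By dynamic programming we test whether the components that remain without $S$ can be divided into two groups, each incident with more than $|S|$ boundary edges. For (c), we explore from $x$ and guess which of the at most $q$ scanned edges are cut. Both searches take $\polylog M$ time.

Every connected overloaded set of volume at most $q$ contains a dirty vertex, since its volume, $d$ and $t$ change only when one of its vertices becomes dirty. Moreover, every overloaded set has an overloaded connected component. This gives property~2. A violating set in an unbreakable part has a side of volume at most $q$, so property~1 follows.

Let $W$ be the total volume of the sides that are split off. The sum of $\vol(X)\log\vol(X)$ over the parts grows by $O(\log M)$ per edge that appears, and splitting off $A$ decreases it by at least $\vol(A)$. Hence $W=O(M\log M)$. This gives the running time and the total size of the output.

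It remains to bound the mass of the output. Write $t(X)=|\partial X|$. Define $g(0)=0$ and $g(t+1)-g(t)=2^{\min\{t,2k\}}$, and let $\Psi=\sum_Xg(t(X))$. Then $\Psi\ge\sum_Xt(X)$, and a deletion decreases $\Psi$ at least as much as it decreases $\sum_Xt(X)$. So the mass of the output is at most the total increase of $\Psi$. An insertion increases $\Psi$ by $O(1)$. Since $g$ is convex with bounded slope, a split that cuts $d$ edges increases $\Psi$ by $O(d)$. The splits in (b) cut at most $\phi W$ edges in total.

A split along a violating set does not increase $\Psi$. To see this, let $t$ be the old boundary size and $t_1\le t_2$ the new ones. Then $t_2\le t-1$ and $t_1+t_2\le t+2k-2$. If $t_1\le2k$, then $g(t_1)<2^{t_1}\le g(t_2+1)-g(t_2)\le g(t)-g(t_2)$. Otherwise, $g(t_1)<4^k(t_1-2k+1)\le4^k(t-t_2)=g(t)-g(t_2)$.

The remaining splits, which we call \emph{exceptional}, are those in (c) with $t(X\setminus A)\le d(A)$. Each of them increases $\Psi$ by $O(1)$. It also decreases $\min\{t(X),2k\}$ for the side that keeps the name, because the new boundary size is below both $t(X)$ and $2k$. This quantity increases only through insertions and through splits in (b), by at most $2u+\phi W$ in total. At most $(W+2M)/q$ names ever belong to a large part, since the initial volumes of the parts and their later growth add up to at most $W+2M$. As $q\ge1/\phi$, there are $O(u+\phi M\log M)$ exceptional splits. So the total increase of $\Psi$ is $O(u+\phi M\log M)$, which is at most $M/4+O(u)$ when $c_0$ is small enough.
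\end{proof}

\subsection{All levels}\label{sec:levels}

To keep $V(G')$ fixed, we give it $m+k$ adjacent pairs of points, to be used by the edges of $G$ as they come and go. Unused pairs have weight zero. We also add a spare vertex $s^*$ of weight zero, which is isolated between operations and is needed only in Section~\ref{sec:comp}. Let $H_0$ be $G'$ with every pair of points contracted. An operation on $G$ consists of $O(1)$ \emph{steps}, each of which inserts or deletes an edge of $H_0$ or changes the weights of an element.

Let $\ell=\lceil\log_2N\rceil$. For $0\le j<\ell$, \emph{level $j$} applies Proposition~\ref{prop:level} to $H_j$, and $H_{j+1}$ is the contracted graph. In every step we process the levels in increasing order. Level $j$ is restarted from the current $H_j$ after every $2^{\ell-j}$ operations, together with all the higher levels. We call the time between two restarts an \emph{epoch}. At a restart, $s^*$ is made a part of its own, so it is a vertex of every $H_j$.

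\begin{lemma}\label{lem:levels}
The hierarchy can be maintained in polylogarithmic amortized time. The changes of $H_j$ have total size $O(2^{\ell-j}\log N)$ in an epoch of level $j$, and $H_\ell$ has $O(1)$ edges. After every step, every vertex of every $H_j$ represents a linked set of $G'$.
\end{lemma}
\begin{proof}
Every level receives $O(1)$ insertions per operation. We claim that $M_j=c_1 2^{\ell-j}$ bounds the mass of $H_j$ in an epoch, for a sufficiently large constant $c_1$. This is clear for $j=0$. By Proposition~\ref{prop:level}, the mass of $H_{j+1}$ in a whole epoch of level $j$ is at most $M_j/4+O(2^{\ell-j})\le M_{j+1}$. In particular, $H_\ell$ has at most $c_1$ edges. The changes of $H_{j+1}$ in this epoch have total size $O(M_j\log M_j)$, whatever the size of the changes of $H_j$. Thus an epoch of level $j$ takes $2^{\ell-j}\polylog N$ time. Finally, the vertices of $H_0$ represent linked sets, and Lemma~\ref{lem:comp} carries this property from each level to the next.
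\end{proof}

\section{Counting the tuples of every pattern}\label{sec:count}

We maintain $C_x$ for every vertex $x$ of every $H_j$. For $j=0$ this is immediate from the definition. Now fix a level $j$ and a part $X$ of $H_j$. We show how to obtain $C_X$ from the $C_x$ with $x\in X$. Degrees and volumes refer to $H_j$, and $E_X$ is the set of edges of $H_j$ incident with $X$.

We treat all isolated vertices of $X$ as a single vertex. Its $C$ is the sum of theirs, because the tables of sets without boundary compose by multiplication. We maintain this sum for every part. We also maintain it for the whole of $H_j$, so that a restart does not have to visit the isolated vertices.

In this section an \emph{atom} is a pair $\alpha=(x,\kappa)$, where $x\in X$ and $\kappa$ has a non-zero coefficient in $C_x$. For a family $F$, let $\kappa_x$ be the product of its tables at $x$, and let $\Lambda(F)$ be the composition~\eqref{eq:comp} of the $\kappa_x$. This is a table of $X$, since $\kappa_x\ge e_x$ and $X$ is linked. By Lemma~\ref{lem:comp} and $P_x=\exp C_x$, we have
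\begin{equation}\label{eq:PX}
P_X=\sum_Fc(F)\Lambda(F).
\end{equation}

For $L\subseteq E_X$, let $\beta(L)=\sum_{x\in X}\beta_x(L\cap\partial x)$, and let $Y_L$ be the set of vertices of $X$ that have more than half of their edges in $L$. Then $\beta(L)$ counts the \emph{exceptions}, that is, the incidences of a vertex of $Y_L$ with an edge outside $L$, and of a vertex of $X\setminus Y_L$ with an edge of $L$. Therefore
\begin{equation}\label{eq:maj}
d(Y_L)+|T(Y_L)\mathbin\triangle(L\cap\partial X)|\le\beta(L).
\end{equation}
Only sets $L$ with $\beta(L)<k$ matter in~\eqref{eq:comp}. We distinguish two cases, according to the volume of $X$.

\subsection{The part is small}

By Lemma~\ref{lem:sparse}, there are $\polylog N$ atoms, and hence $\polylog N$ families. To evaluate $\Lambda(F)(I,B)$, we try all sets of fewer than $k$ exceptions. Once they are fixed, $L$ is determined up to complementation within each connected component of $H_j[X]$. The choice is forced by $B$ in a component that has a boundary edge, and it is irrelevant in any other component that has no atom of $F$. Only $\polylog N$ sets $B$ have $\beta_X(B)<k$. Thus we can compute $P_X$ from~\eqref{eq:PX}, and then $C_X$, in $\polylog N$ time.

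\subsection{The part is large}

Put $q'=q+k$ and $\Delta=2(k+r+1)q'$, so that $Q=4\Delta$ and $|E_X|>2\Delta$.

\begin{lemma}\label{lem:light}
Let $\beta(L)<k$. Then (a) $|L|\le q'$ or $|E_X\setminus L|\le q'$, and (b) if $|L|\le q'$, then $\beta(L)\ge|L\cap\partial X|$.
\end{lemma}
\begin{proof}
By~\eqref{eq:maj} and unbreakability, $Y_L$ or $X\setminus Y_L$ has volume at most $q$. Every edge of $L$ is incident with $Y_L$ or is part of an exception, and likewise for $E_X\setminus L$ and $X\setminus Y_L$. This gives (a). If $|L|\le q'$, then $\vol(Y_L)\le4q'<Q-q$, so it is $Y_L$ that has volume at most $q$. By Proposition~\ref{prop:level} it is not overloaded. So $t(Y_L)\le d(Y_L)$, and~\eqref{eq:maj} gives (b).
\end{proof}

A vertex of $X$ is \emph{heavy} if its degree exceeds $\Delta$, and \emph{light} otherwise. Heavy vertices represent wide sets. Two edges are \emph{joined} if they share a light vertex of $X$, and the \emph{components} of an edge set are taken with respect to this relation. If $|L|\le\Delta/2$, then a heavy vertex $x$ contributes $|L\cap\partial x|$ to $\beta(L)$, so $\beta$ is additive over the components of $L$. A \emph{chunk} is a connected edge set $L$ with $|L|\le q'$ and $\beta(L)<k$. The chunks that contain a given edge can be listed in $\polylog N$ time: we explore through light vertices, and guess the exceptions and the sides of the vertices where they occur.

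The \emph{anchor} $S_\alpha$ of an atom $\alpha=(x,\kappa)$ is $\partial x$ if $x$ is light, and is the least support of $\kappa$ if $x$ is heavy. Its \emph{excess} is $g_\alpha(I,L)=\kappa(I_\alpha,L\cap S_\alpha)-e_x(L\cap S_\alpha)\ge0$, where $I_\alpha$ is the part of $I$ that belongs to its labels. By the definitions of products and supports, if $|L|\le\Delta/2$, then the sum in~\eqref{eq:comp} and the value
\[
\mathrm{cost}(I,L)=\beta(L)+\sum_{\alpha\in F}g_\alpha(I,L)
\]
are equal after truncation at $k$.

Let $S(F)$ be the union of the anchors of $F$. A set $L$ is \emph{admissible} for $F$ and $B$ if each of its components is a chunk that meets $S(F)$, and $B\cap S(F)\subseteq L\cap\partial X\subseteq B$. For $|B|<k$ we define
\begin{equation}\label{eq:orient}
\Lambda^\circ(F)(I,B)=\min\Bigl\{k,\ |B|+\min_{L\text{ admissible}}\Bigl(\sum_{L'}\bigl(\beta(L')-|L'\cap\partial X|\bigr)+\sum_{\alpha\in F}g_\alpha(I,L)\Bigr)\Bigr\},
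\end{equation}
where $L'$ ranges over the components of $L$. All the summands are non-negative by Lemma~\ref{lem:light}(b), so $\Lambda^\circ(F)$ is an oriented table. We read its value as $k$ when $|B|\ge k$. The \emph{region} of an atom is the union of its anchor and of all chunks that meet its anchor. Two atoms are \emph{near} if their regions contain equal or joined edges.

\begin{lemma}\label{lem:local}
(a) $\Lambda(F)(I,B)=\min\{\Lambda^\circ(F)(I,B),\ \Lambda^\circ(F)(\bar I,\bar B)\}$.
(b) The boundary edges in the regions of $F$ form a support of $\Lambda^\circ(F)$.
(c) If no atom of $F_1$ is near an atom of $F_2$, then $\Lambda^\circ(F_1\cup F_2)=\Lambda^\circ(F_1)\Lambda^\circ(F_2)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:light}(a) and the symmetry of tables, (a) follows if we show that $\Lambda^\circ(F)(I,B)$ is the minimum cost, truncated at $k$, of a set $L$ with $|L|\le q'$ and $L\cap\partial X=B$. For $|B|\ge k$ this is Lemma~\ref{lem:light}(b), so let $|B|<k$.

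Take such a set of cost below $k$, and discard its components that miss $S(F)$. What remains is admissible and has the same excesses. By Lemma~\ref{lem:light}(b), every discarded component contributed at least its number of boundary edges to the cost. So~\eqref{eq:orient} is at most the cost.

Conversely, let $L$ be admissible with value below $k$ in~\eqref{eq:orient}. Then fewer than $k$ of its components have $\beta>0$. A component with $\beta=0$ touches only light vertices of $X$ and contains all their edges. Since it meets an anchor, one of these vertices carries an atom. So there are at most $r$ such components, and $|L\cup B|\le(k+r)q'+k\le\Delta/2$. Adding $B\setminus L$ to $L$ changes no excess and increases $\beta$ by at most $|B\setminus L|$. Hence the cost of $L\cup B$ is at most the value of $L$. Finally, $|L\cup B|\le q'$ by Lemma~\ref{lem:light}(a), because $|E_X|>2\Delta$. This proves (a).

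Anchors and admissible sets lie in the regions of $F$, so the inner minimum in~\eqref{eq:orient} depends only on the edges of $B$ in these regions. This gives (b). In the situation of (c), no chunk meets both $S(F_1)$ and $S(F_2)$, and chunks of the two kinds are disjoint and not joined. So the admissible sets for $F_1\cup F_2$ are exactly the unions of an admissible set for $F_1$ and one for $F_2$, and the inner minima add.
\end{proof}

By Lemmata~\ref{lem:cluster} and~\ref{lem:local}(c), the logarithm of $\sum_Fc(F)\Lambda^\circ(F)$ is
\begin{equation}\label{eq:Ccirc}
C^\circ_X=\sum_{F\text{ connected}}c(F)\,(\Lambda^\circ)^T(F).
\end{equation}
If $X$ is wide, then $|B|<k$ implies $|\bar B|\ge k$, and so $C_X=C^\circ_X$ by Lemma~\ref{lem:local}(a) and~\eqref{eq:PX}. If $X$ is narrow, then it has $O(1)$ oriented tables. In that case we compute $\exp C^\circ_X$, convert each of its tables by Lemma~\ref{lem:local}(a) to obtain $P_X$, and take the logarithm. This needs $O(1)$ arithmetic operations.

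\begin{lemma}\label{lem:update}
For a large part $X$, we can compute $C^\circ_X$ in $\vol(X)\polylog N$ time. If the part is large both before and after a step, we can update $C^\circ_X$ in $\polylog N$ time per edge or atom of the part that has changed.
\end{lemma}
\begin{proof}
Here an edge has changed if it has appeared, disappeared, moved, or become a boundary edge. An atom has changed if it has appeared, disappeared, or received a new coefficient.

By Lemma~\ref{lem:sparse}, every edge lies in the anchors of $\polylog N$ atoms, and every vertex has $O(1)$ atoms with an empty anchor. We index the atoms by the edges of their anchors. By listing chunks, we can find in $\polylog N$ time the region of an atom, the atoms whose regions contain a given edge, and the atoms near a given atom. So every atom lies in $\polylog N$ connected families. We evaluate $\Lambda^\circ$ for a family in $\polylog N$ time, by Lemma~\ref{lem:local}(b) and because only sets with at most $k+r$ components matter in~\eqref{eq:orient}. This proves the first claim.

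We store the terms of~\eqref{eq:Ccirc} with their atoms, and the atoms with the edges of their regions. After a step, consider every vertex that is incident with a changed edge and is light before or after the step. We declare all its edges and atoms changed as well, which increases the number of changes by a factor of $\polylog N$ at most. Call an atom \emph{affected} if it has changed, or if its old or new region contains a changed edge. A heavy vertex influences~\eqref{eq:orient} only through the edges of the chunks and through the stored forms of its tables. So a family without affected atoms keeps both its connectedness and its term. We subtract the old terms that contain an affected atom, and add the new ones.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

In every step we first update the hierarchy, and then we update the $C_X$ level by level. A part that is new, or has just become large, or has just been created by a restart, is computed from scratch. A small part is recomputed if one of its edges or atoms has changed. All other parts are handled by Lemma~\ref{lem:update}. If a part is large and wide both before and after the step, we read the changes of $C_X$ from those of $C^\circ_X$. Otherwise we compare the old and the new $C_X$ in full. By Lemma~\ref{lem:sparse}, this takes $\polylog N$ time per change of $\partial X$, plus $\polylog N$. In all cases, only the coefficients that have really changed are passed to the next level. They are integers of $O(\log N)$ bits, by the formula for $\Lambda^T$.

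It remains to count these coefficients. Consider a step in which the changes of $H_{j+1}$ have total size $s$. The value $C_X$ depends only on the set that $X$ represents in $G'$, on the edges incident with this set, and on the weights inside it. So it can change only if $X$ is split, or if $X$ is one of the at most two parts touched by the step in $G'$. For such a part, let $U$ be the set that it loses. Apart from the updated edge, every edge of $\delta(U)$ is moved or created by a vertex split of $H_{j+1}$. The same is true for the boundary edges of a new part. By Lemmata~\ref{lem:sparse} and~\ref{lem:stable}, only $O(1+s)$ atoms of $H_{j+1}$ change. This bound does not depend on how many atoms changed on the lower levels.

Hence the work in an epoch of level $j$ is $\polylog N$ times the sum of the mass of $H_j$, the number of steps, and the sizes of the changes of $H_j$, plus the volumes of the parts that are split off. By Lemma~\ref{lem:levels} and the proof of Proposition~\ref{prop:level}, this is $2^{\ell-j}\polylog N$. Summing over the levels gives polylogarithmic amortized time.

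Finally, $H_\ell$ has $O(1)$ edges, and $V(G')$ is linked because it has no boundary. So after every operation we can compute $P_{V(G')}$ from the vertices of $H_\ell$, as for a small part. Its tables with labels $[r]$ are the patterns, and their coefficients are the required sums. \qed

\section{Counting cuts and reporting the \texorpdfstring{$k$}{k}-edge-connected components}\label{sec:comp}

\subsection{Proof of Corollary~\ref{cor:main}}

For (a) and (b), we apply Theorem~\ref{thm:main} with threshold $r+2$, giving weight $1$ to the edges and weight $0$ to the vertices. The pattern tells whether $a_i=a_j$. Indeed, if the two edges are equal, no set separates their first points, and otherwise a set $Y$ with $|\delta(Y)|=2$ does.

Let the edges of $a$ be distinct, and let $\nu(I)\le r$ be the number of them that have exactly one point indexed by $I$. Remove from $G'$ the middle edges of their paths, and group the points by connected component. Then $\pi_a(I)=\nu(I)$ if and only if $I$ is a union of groups. So the pattern determines the groups. The groups, in turn, determine how many components the removal creates. The edges form a minimal cut if and only if there are exactly two groups and every edge has a point in each. We add the counts of the appropriate patterns and divide by $r!$.

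For (d), we add two more positions, whose weights are zero except that during a query they are $1$ on the two query vertices. The groups tell whether these vertices are separated. For (c), we use threshold $k$ and two positions, with weight $1$ on the vertices. We add the counts of the patterns that have value $k$ on $I=\{1\}\times[2]$, subtract $n$, and divide by $2$. \qed

\subsection{Proof of Theorem~\ref{thm:comp}}

We run the algorithm with $r=1$ and with weight $1$ on the vertices of $G$. Then $C_x=\sum_{v\in x}\kappa_{x,v}$. So an atom $(x,\kappa)$ stands for the set of vertices $v\in x$ with $\kappa_{x,v}=\kappa$, and its coefficient is the size of this set. By Lemma~\ref{lem:comp}, this set is contained in the set of the atom $(X,\Lambda(\{(x,\kappa)\}))$ of the next level, which we make its parent. In a large part we insert an intermediate node for every oriented table, so that few links change when the part passes between wide and narrow. Atoms of isolated vertices get no parent.

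This defines a forest of depth $O(\log N)$ whose leaves are vertices of $G$. The algorithm of Section~\ref{sec:count} recomputes a parent whenever it may have changed. Every node keeps its children in a search tree, ordered by their least descendant leaves. A change of parent then costs $O(\log^2N)$ time.

To answer a query for a vertex $s$, we insert $k$ parallel edges between $s$ and $s^*$. Now a vertex $v$ is $k$-edge-connected to $s$ if and only if it is $k$-edge-connected to $s^*$. Since $s^*$ is a vertex of $H_\ell$ by itself, Lemma~\ref{lem:comp} shows that this depends only on $H_\ell$ and on the atom of $H_\ell$ that stands for $v$. We test each of the $O(1)$ atoms at non-isolated vertices of $H_\ell$ by brute force. The component of $s$ is the union of the sets of the accepted atoms. Each of its members is connected to $s^*$, so it never lies in an isolated vertex of any $H_j$, and it is a descendant of an accepted atom. We obtain the size of the component from the coefficients, its least vertex from the search trees, and the list of its members by traversing the forest. Then we delete the $k$ edges. \qed

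\end{document}
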